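\documentclass[oneside,10pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumerate}
\usepackage[parfill]{parskip}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\un}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\fin}{f_{\mathrm{in}}}
\newcommand{\pv}{\mathrm{p.v.}}

\newcounter{num}\numberwithin{num}{section}
\numberwithin{equation}{section}
\newtheorem{theorem}[num]{Theorem}
\newtheorem{proposition}[num]{Proposition}
\newtheorem{lemma}[num]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[num]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[num]{Remark}

\title[Optimal conditional decay for non-cutoff Boltzmann]{Gaussian bounds and optimal conditional decay for the non-cutoff Boltzmann equation in a domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

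\begin{document}

\begin{abstract}
We study the pointwise velocity decay of suitable weak sub-solutions, in the sense of Imbert and Loher, of the inhomogeneous non-cutoff Boltzmann equation in a bounded domain. We assume bounds on the mass, energy and entropy densities, and we cover the whole range $0\le\gamma+2s\le2$. Every such sub-solution generates the decay $|v|^{-q_*}$ with $q_*=d+1+\frac d{2s}\min(\gamma,0)$, and this exponent is optimal in the class. For hard potentials, the decay $\exp(-c|v|^{\gamma/(1-s)})$ appears if and only if collisions do not create energy, and the order $\gamma/(1-s)$ is optimal. Under the same condition, which is automatic for $\gamma\le0$, Gaussian upper bounds propagate uniformly in time.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Boltzmann equation}

Let $d\ge2$, let $\Omega\subset\R^d$ be a bounded $C^1$ domain and let $T\in(0,+\infty]$. We study non-negative functions $f=f(t,x,v)$ governed by
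\begin{equation}\label{e:boltzmann}
(\partial_t+v\cdot\nabla_x)f=Q(f,f)\qquad\text{in }(0,T)\times\Omega\times\R^d,
\end{equation}
where
\[
Q(f,F)(v)=\iint_{\R^d\times\mathbb S^{d-1}}\big(f(v_*')F(v')-f(v_*)F(v)\big)|v-v_*|^\gamma b(\cos\theta)\dd\sigma\dd v_* .
\]
Here $v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma$, $v_*'=v+v_*-v'$, and $\theta$ is the angle between $\sigma$ and $v-v_*$. The kernel has a singularity of order $2s$ at $\theta=0$. Since $Q(f,f)$ only depends on $b(\cos\theta)+b(-\cos\theta)$, we may normalise it as in \cite{S,IMS,IL}:
\[
b(\cos\theta)=2^{1-d}\,\tilde b(\theta)\,(\sin\tfrac\theta2)^{1-d-2s}(\cos\tfrac\theta2)^{\gamma+2s+1},\qquad 0<\tilde b_-\le\tilde b\le\tilde b_+ .
\]
Throughout the article,
\[
s\in(0,1)\qquad\text{and}\qquad 0\le\gamma+2s\le2 .
\]

Let $n$ be the outward normal and $\Gamma_-=\{(x,v)\in\partial\Omega\times\R^d:v\cdot n<0\}$. In the framework of \cite{IL}, the boundary condition only enters through a function $f_b\ge0$ on $(0,T)\times\Gamma_-$.
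\begin{enumerate}[(i).]
\item {\sc In-flow}: $f_b$ is the prescribed datum.
\item {\sc Bounce-back and specular reflection}: $f_b=0$.
\item {\sc Diffuse and Maxwell reflection}: $f_b=\iota(x)c_\mu e^{-|v|^2}\int_{w\cdot n>0}f(t,x,w)\,(w\cdot n)\dd w$, with $0\le\iota\le1$ and a normalising constant $c_\mu$.
\end{enumerate}
In the last case we take the outgoing flux to be bounded, as is done in \cite{IL}. This holds when the trace of $f$ obeys the mass and energy bounds below. The hypotheses on $f_b$ in our theorems are then a restriction only for in-flow.

\subsection{Hydrodynamical quantities}

All our estimates are conditional on the following bounds, assumed for almost every $(t,x)$:
\begin{equation}\label{e:hydro}
0<m_0\le\int_{\R^d}f\dd v\le M_0,\qquad\int_{\R^d}f|v|^2\dd v\le E_0,\qquad\int_{\R^d}f\ln f\dd v\le H_0 .
\end{equation}
They also bound $\int f\ln_+f\dd v$, so the functions $f(t,x,\cdot)$ are uniformly integrable.

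\subsection{The collision operator}

By Carleman's representation and the cancellation lemma \cite{ADVW,S},
\[
Q(f,F)=L_fF+c_bFS_f,\qquad L_fF(v)=\pv\int\big(F(v')-F(v)\big)K_f(v,v')\dd v',\qquad S_f=f*|\cdot|^\gamma,
\]
where $c_b=\int b\,\big((\cos\frac\theta2)^{-d-\gamma}-1\big)\dd\sigma\in(0,\infty)$ and
\begin{equation}\label{e:K}
K_f(v,v+z)=|z|^{-d-2s}\int_{y\perp z}f(v+y)|y|^{\gamma+2s+1}\,\tilde b(\theta)\dd y,\qquad\tan\tfrac\theta2=\frac{|z|}{|y|}.
\end{equation}

\subsection{Suitable weak sub-solutions}

A \emph{barrier} is a bounded function $A(t,v)>0$ such that $\partial_tA$ and $D_v^2A$ are bounded and continuous, locally in time. To a barrier we associate
\[
g=(f-A)_+,\qquad h=\min(f,A),\qquad\chi=\un_{\{f>A\}} .
\]
Inside integrals against $K_f(v,v')$, a prime denotes evaluation at $v'$.

\begin{definition}[Suitable weak sub-solutions, after \cite{IL}]\label{d:suitable}
A function $f\ge0$ satisfying \eqref{e:hydro} is a \emph{suitable weak sub-solution} if, for every barrier with $\inf A>0$, we have in $\mathcal D'((0,T))$
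\begin{multline}\label{e:suitable}
\frac{\dd}{\dd t}\iint g\dd v\dd x+\iiint\big[(1-\chi)g'+\chi(A'-f')_+\big]K_f(v,v')\dd v'\dd v\dd x\\
\le\iint\chi\big(L_fA+c_bAS_f-\partial_tA\big)\dd v\dd x+\iint_{\Gamma_-}(f_b-A)_+|v\cdot n|\dd v\dd S(x).
\end{multline}
It has the \emph{initial datum} $\fin$ if $\frac1t\int_0^t\|f(\tau)-\fin\|_{L^1(\Omega\times\R^d)}\dd\tau\to0$ as $t\to0$.
\end{definition}

\begin{remark}[Truncated Convex Inequalities]
The inequalities of \cite{IL} involve a function $A$ and a level $a>0$. After their two dissipation terms are added, they only depend on $A+a$, and they become \eqref{e:suitable} for that barrier. Our upper bounds only use barriers that are radial in $v$. They use nothing about $\Omega$ except that it has finite measure. In particular, they apply to smooth rapidly decaying solutions on the torus.
\end{remark}

\subsection{Creation of energy}

Definition~\ref{d:suitable} contains no conservation of energy, and for hard potentials this matters. For $L\ge1$, let
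\[
W_L(v)=\frac{\jb v^2}{1+\jb v^2/L},\qquad
\Delta_L(v,v_*)=|v-v_*|^\gamma\,\pv\!\int b\,\big(W_L(v')+W_L(v_*')-W_L(v)-W_L(v_*)\big)\dd\sigma .
\]
The quantity $\Pi_L(f)=\frac12\iint f(v)f(v_*)\Delta_L\dd v\dd v_*$ is the weak form of $\int Q(f,f)W_L\dd v$.

\begin{definition}[No creation of energy]\label{d:energy}
We say that $f$ \emph{creates no energy} in a bounded interval $(t_1,t_2)$ if
\[
\liminf_{L\to\infty}\int_{t_1}^{t_2}\!\!\int_\Omega\Pi_L(f)\dd x\dd t\le0 .
\]
\end{definition}

\begin{remark}[The energy inequality]\label{r:energy}
This property always holds if $\gamma\le0$ (Lemma~\ref{l:delta}). Suppose that $f$ solves \eqref{e:boltzmann} weakly against the test functions $W_L$. Then the integral above is the increment of $\iint fW_L$ plus its flux through $\partial\Omega$, and the condition is the usual global energy inequality. For specular or bounce-back reflection, it says that the total energy at time $t_2$ is not larger than at time $t_1$.
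\end{remark}

\subsection{Main results}

A constant is \emph{universal} if it only depends on $d,\gamma,s,\tilde b_\pm$ and the constants in \eqref{e:hydro}. We set
\[
q_*=d+1+\frac d{2s}\min(\gamma,0)\in[1,d+1].
\]
In Theorems~\ref{t:poly}, \ref{t:hard} and \ref{t:gauss}, $f$ is a suitable weak sub-solution and the estimates hold almost everywhere in $(0,T)\times\Omega\times\R^d$. No constant depends on $T$ or $\Omega$.

\begin{theorem}[Conditional polynomial decay]\label{t:poly}
Let $q\in[0,q_*]$ and $f_b\le C_b(1+t^{-\frac d{2s}})\jb v^{-q}$. Then
\[
f(t,x,v)\le C\big(1+t^{-\frac d{2s}}\big)\jb v^{-q},
\]
where $C$ only depends on $C_b$ and universal constants.
\end{theorem}

\begin{theorem}[Appearance of exponential decay]\label{t:hard}
Let $\gamma>0$ and $\rho=\frac\gamma{1-s}\in(0,2]$. Let $f_b\le C_be^{-\beta|v|^2}$ with $\beta>0$. The following are equivalent.
\begin{enumerate}[(i).]
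\item $f$ creates no energy in $(t_1,t_2)$, whenever $0<t_1<t_2<T$.
\item $f\jb v^{2+\gamma}\in L^1((t_1,t_2)\times\Omega\times\R^d)$, whenever $0<t_1<t_2<T$.
\item There are $C,c,\kappa>0$ such that, with $\bar t=\min(t,1)$,
\[
f(t,x,v)\le C\,\bar t^{\,-\kappa}\exp\Big(-c\min\big\{t^{\frac1{1-s}}\jb v^{\rho},\ \bar t^{\,\kappa}\jb v^2\big\}\Big).
\]
\end{enumerate}
When they hold, $\kappa$ is universal, and $C,c$ only depend on $C_b,\beta$ and universal constants.
\end{theorem}

\begin{theorem}[Propagation of Gaussian bounds]\label{t:gauss}
Let $\varrho\in(0,2]$ and $\beta>0$. Assume that $f$ has an initial datum and that $\fin,f_b\le C_be^{-\beta|v|^\varrho}$. If $\gamma>0$, assume that $f$ creates no energy in $(0,t)$ for each $t<T$. Then
\[
f(t,x,v)\le Ce^{-\alpha|v|^\varrho},
\]
where $C,\alpha>0$ only depend on $C_b,\beta,\varrho$ and universal constants.
\end{theorem}

The exponents $q_*$ and $\rho$ cannot be increased, and the condition on the energy cannot be removed.

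\begin{theorem}[Optimality]\label{t:sharp}
\leavevmode
\begin{enumerate}[(a).]
\item Let $q>q_*$. There are $m_0,M_0,E_0,H_0$ and $c>0$ with the following property. For every $V\ge1$ there is a suitable weak sub-solution on $(0,1)$, with $f_b=0$ and integrable entropy production, such that
\[
\operatorname*{ess\,sup}_{x\in\Omega}f(t,x,v)\ge c\jb v^{-q}\qquad\text{for all }t\in(0,1),\ |v|\le V .
\]
\end{enumerate}
Assume now that $d=3$, $\gamma\in(0,1]$, and that $\tilde b(\theta)$ has a limit as $\theta\to0$.
\begin{enumerate}[(a).]\setcounter{enumi}{1}
\item There is a weak solution $f=f(t,|v|)$ of \eqref{e:boltzmann} on $(0,2)$ which is Maxwellian for $t\le1$, and for which $\jb v^qf$ is unbounded near $t=1$ for every $q>d+2$. It is a suitable weak sub-solution with $f_b=0$, and its entropy production is integrable.
\item There is an energy-conserving solution $f=f(t,|v|)$, smooth for $t>0$, such that
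\[
f(t,v)\ge\exp\big(-(1+Ct)^{\frac1{1-s}}\jb v^\rho\big)\qquad\text{for all }t>0,\ v\in\R^3 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}[Large times]
For $t\ge1$, the bound of Theorem~\ref{t:hard} consists of a Gaussian core and of a tail $\exp(-c(t\jb v^\gamma)^{1/(1-s)})$. Maxwellians show that the first is sharp, and (c) that the second is, up to the constants. When $\gamma+2s=2$, a Gaussian bound appears instantly.
\end{remark}

\subsection{Comments}

\paragraph{\sc Comparison with the theorem of Imbert and Loher.}
The main result of \cite{IL} gives the decay $\jb v^{-q}$ for $q\le q_{\mathrm{nsl}}$. It assumes $0<\gamma+2s\le1$ and an integrable entropy production. Theorem~\ref{t:poly} drops the second assumption and covers $0\le\gamma+2s\le2$, including the critical case $\gamma+2s=0$ left open there. Theorems~\ref{t:hard}, \ref{t:gauss} and \ref{t:sharp} answer two further questions of \cite{IL}: whether hard potentials generate arbitrary decay, and whether Gaussian bounds propagate.

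We have $q_{\mathrm{nsl}}=q_*$ for $\gamma\ge-\frac{2sd}{d+2s}$. Below this threshold, the value printed in \cite{IL} is $d+1-\frac{d(2-\gamma)}{d+2s}$, and it is described there as weaker than $q_*$. This is so for $-\gamma<4s/d$, where Theorem~\ref{t:poly} improves it. For $-\gamma>4s/d$ the printed value exceeds $q_*$. The proof in \cite{IL} also uses $q\le q_*$, and Theorem~\ref{t:sharp}(a) shows that $q_{\mathrm{nsl}}$ has to be read as the smaller of the two numbers.

\paragraph{\sc An $L^1$ method.}
We estimate the mass, and then the energy, of the excess $g=(f-A)_+$. Comparison in $L^1$ was used for the cutoff equation by Gamba, Panferov and Villani \cite{GPV}. Of the two dissipation terms in \eqref{e:suitable}, the second is the ``good extra term'' of \cite{OS,IL}. The first is exploited with the second velocity fixed, as in \cite{GIS}, and this gives access to the critical case.

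\paragraph{\sc Main ideas.}
For exponential decay we use barriers $N\jb v^{-q}\exp(-\varphi(\jb v^2))$, with $\varphi$ concave and of small slope. The polynomial factor keeps the exponential moment of $h$ bounded independently of $N$. Choosing a small rate to tame the nonlinearity is an idea from the moment method of \cite{ACGM}. We then estimate the collision operator at large velocities in the spirit of \cite{IMS}.

The new difficulty is that $f$ is not known to lie below the barrier. This leaves terms that are linear in $g$, and for $\gamma>0$ they lose a power of $|v|$. We show that \eqref{e:suitable} contains a weighted inequality, obtained by superposing barriers. With the energy as the weight, the worst terms recombine into the creation of energy. A similar cancellation underlies the uniqueness theorem of Mischler and Wennberg \cite{MW}.

\subsection{Review of literature}

\paragraph{\sc Velocity moments.}
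For the homogeneous equation with hard potentials, Gaussian moments go back to Bobylev \cite{B}; see also \cite{ACGM} and, without cutoff, \cite{TAGP}. Fournier \cite{F} proved that, without cutoff, integral exponential moments of order $\min(\frac\gamma{1-s},2)$ are created and that those of order at most $2$ propagate. Theorems~\ref{t:hard} and \ref{t:gauss} are pointwise and inhomogeneous counterparts of his results. The energy of a homogeneous weak solution cannot decrease \cite{MW,Lu}, but it can increase \cite{W99,LW}. Theorem~\ref{t:sharp}(b) adapts the construction of these last two works.

\paragraph{\sc Pointwise bounds and decay.}
Gaussian upper bounds are known for the homogeneous cutoff equation \cite{GPV} and, conditionally, for the inhomogeneous Landau equation \cite{CSS}. Propagation of stretched exponential bounds for the homogeneous non-cutoff equation is studied in \cite{GPT}. Under \eqref{e:hydro}, boundedness is due to Silvestre \cite{S} and, in domains, to Ouyang and Silvestre \cite{OS}.

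The closest work besides \cite{IL} is that of Imbert, Mouhot and Silvestre \cite{IMS}, on classical periodic solutions. They obtain the exponent $q_*$. For $\gamma>0$ they obtain every polynomial rate, provided the solution is known beforehand to decay fast enough. They list exponential bounds, Gaussian bounds and the removal of this proviso as open problems. The later estimates in \cite{CS,HST} and those of Golding, Henderson and Silvestre \cite{GHS}, which concern other parameters or other conditions, are also polynomial. To our knowledge, Theorems~\ref{t:hard} and \ref{t:gauss} are new even for smooth periodic solutions.

\subsection{Open questions}

Very soft potentials, $\gamma+2s<0$, are not treated here. The functions in Theorem~\ref{t:sharp}(a) are sub-solutions and not solutions. They show that no argument based on \eqref{e:suitable} alone can improve $q_*$. For $\gamma\le0$, we do not know whether the local structure of the transport term allows solutions to do better.

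\subsection{Notation}

We write $\jb v=(1+|v|^2)^{1/2}$ and $a_\pm=\max(\pm a,0)$. The letters $C,c$ denote positive universal constants unless stated otherwise, and $C_q$ may also depend on $q$.

A time is \emph{regular} if it is a Lebesgue point of $t\mapsto f(t)\in L^1(\Omega\times\R^d)$. If $f$ has an initial datum, $t=0$ also counts as regular. Almost every time is regular, and \eqref{e:suitable} can be integrated between any two regular times.

\section{Preliminaries}

\subsection{The collision operator}

We use the two standard representations (see \cite{S,IMS})
\begin{align}
\int\phi(v')K_f(v',v)\dd v'&=\iint f(v_*)\phi(v')|v-v_*|^\gamma b\dd\sigma\dd v_*,\label{e:rep1}\\
\int\phi(v')K_f(v,v')\dd v'&=\int f(w)|v-w|^{\gamma+2s}\int_{z\perp v-w}\phi(v+z)\dd\nu(z)\dd w .\label{e:rep2}
\end{align}
Here $\dd\nu=\tilde b(\theta)|z|^{1-d-2s}\dd z$ with $\tan\frac\theta2=|z|/|v-w|$. The measure $\nu$ is even. Both $\nu(|z|>r)$ and $\nu(r<|z|<2r)$ are comparable to $r^{-2s}$, and $\int_{|z|<r}|z|^2\dd\nu\le Cr^{2-2s}$. By \eqref{e:hydro},
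\[
\int f(w)|v-w|^{\gamma+2s}\dd w\le C\jb v^{\gamma+2s},\qquad\text{and}\qquad S_f\le C\jb v^\gamma\quad\text{if }\gamma\ge0 .
\]

Let $p$ be the common orthogonal projection of $v$ and $w$ onto $(v-w)^\perp$. Then $|p|\le\min(|v|,|w|)$ and, for $z\perp v-w$,
\begin{equation}\label{e:geom}
\jb{v+z}^2=\jb v^2+|z|^2+2p\cdot z\ge\jb v^2-|w|^2 .
\end{equation}
Moreover, for $0<\ell\le\jb v$,
\begin{equation}\label{e:elem}
|v-w|^{\gamma+2s}\big(1+|p|/\ell\big)^{2s}\le C\jb v^{\gamma+2s}\big(1+|w|^2/\ell^2\big).
\end{equation}
This is clear if $|w|\le\jb v$. Otherwise the left-hand side is at most $C\jb v^{\gamma+2s}(|w|/\jb v)^2(\jb v/\ell)^2$.

Finally, if $\gamma<0$, then $\|S_F\|_\infty\le C\|F\|_1^{1+\gamma/d}\|F\|_\infty^{-\gamma/d}$. Hence, for all $\gamma$ and all bounded time intervals,
\begin{equation}\label{e:small-a}
\iiint a\un_{\{f>a\}}S_f\dd v\dd x\dd t\le\iiint fS_{\min(f,a)}\dd v\dd x\dd t\xrightarrow[a\to0]{}0 .
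\end{equation}
For $\gamma\ge0$ this follows from dominated convergence.

\subsection{Truncated energies}

Consider a collision $(u,w)\to(u',w')$. Set $r=|u-w|$ and $z=u'-u=w-w'$, so that $|z|=r\sin\frac\theta2$. For $\lambda>0$,
\begin{equation}\label{e:angular}
\int_{|z|<\lambda}b|z|^2\dd\sigma\le Cr^{2s}\min(r,\lambda)^{2-2s},\qquad\int_{|z|\ge\lambda}b\dd\sigma\le C(r/\lambda)^{2s}.
\end{equation}
At fixed $\theta$, the mean of $z$ is $|z|^2(w-u)/r^2$. We have $|\nabla W_L|\le2\jb v$ and $|D^2W_L|\le C$, uniformly in $L$. Taylor's formula therefore gives, for the means at fixed $\theta$,
\begin{equation}\label{e:means}
\begin{aligned}
\big|\operatorname{mean}\big(W_L(u')-W_L(u)\big)\big|&\le C\big(1+\jb u/r\big)|z|^2,\\
\big|\operatorname{mean}\big(W_L(u')+W_L(w')-W_L(u)-W_L(w)\big)\big|&\le C|z|^2 .
\end{aligned}
\end{equation}
We define
\[
T_L(u,w)=r^\gamma\,\pv\int b\,\big(W_L(u')-W_L(u)\big)\dd\sigma,
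\]
so that $\Delta_L(u,w)=T_L(u,w)+T_L(w,u)$. For fixed $L$, both $W_L$ and $\nabla W_L$ are bounded. Splitting at $|z|=1$ yields
\begin{equation}\label{e:T}
|\Delta_L|\le C_Lr^{\gamma+2s},\qquad|T_L|\le C_L\big(r^{\gamma+2s}+r^{\gamma+1}\un_{r<1}\big).
\end{equation}
The second bound also holds if the integral defining $T_L$ is restricted to $|z|>\delta$.

\begin{lemma}[Collisions do not destroy energy]\label{l:delta}
We have $\Delta_L\to0$ pointwise as $L\to\infty$, and
\[
|\Delta_L(u,w)|\le Cr^{\gamma+2},\qquad\Delta_L(u,w)\ge-C\jb u^2\jb w^2 .
\]
Consequently, $f$ creates no energy in $(t_1,t_2)$ if and only if
\begin{equation}\label{e:delta-plus}
\liminf_{L\to\infty}\int_{t_1}^{t_2}\!\!\int_\Omega\iint f(u)f(w)(\Delta_L)_+\dd u\dd w\dd x\dd t=0 .
\end{equation}
This is the case if $f\jb v^{2+\gamma}\in L^1((t_1,t_2)\times\Omega\times\R^d)$, and in particular if $\gamma\le0$.
\end{lemma}

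\begin{proof}
The first bound follows from \eqref{e:angular} and \eqref{e:means}. The convergence holds because $W_L\to\jb v^2$ and $\jb v^2$ is a collision invariant.

For the lower bound we may assume $|u|\le|w|$. The function $W_L$ is an increasing and subadditive function of $\jb v^2$, and $\jb{u'}^2+\jb{w'}^2\ge\jb w^2$. Hence $W_L(u')+W_L(w')\ge W_L(w)$, and the integrand of $\Delta_L$ is at least $-\jb u^2$. We use this for $|z|\ge\jb u$, and \eqref{e:means} for $|z|<\jb u$. By \eqref{e:angular},
\[
\Delta_L\ge-Cr^{\gamma+2s}\jb u^{2-2s}\ge-C\jb w^2\jb u^2 .
\]
The last assertions follow from dominated convergence.
\end{proof}

\section{Coercivity estimates and polynomial decay}

\subsection{Coercivity}

The next lemma is a variant of the non-degeneracy estimates of \cite{S,GIS}. We include its short proof.

\begin{lemma}[Coercivity in both variables]\label{l:coercivity}
There is a universal $\eps_0\in(0,\frac12)$ such that the following holds. If $0<r\le\eps_0\jb v$ and $|Z|\le\eps_0r^d/\jb v$, then
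\[
\min\bigg(\int_{B_r(v)\setminus Z}K_f(v,v')\dd v',\ \int_{B_r(v)\setminus Z}K_f(v',v)\dd v'\bigg)\ge c\jb v^{\gamma+2s}r^{-2s}.
\]
\end{lemma}

\begin{proof}
By \eqref{e:hydro}, there are universal $R_0,c_0$ such that the set $P=\{w\in B_{R_0}:f(w)\ge c_0\}$ has measure at least $c_0$. For a universal $c_0'>0$, at least half of $P$ satisfies $|v-w|\ge c_0'\jb v$. Let
\[
k(v,v')=K_{\un_P}(v,v')\un_{\{r/2<|v-v'|<r\}}\le K_f(v,v')/c_0 .
\]
By \eqref{e:K}, both $k(v,v')$ and $k(v',v)$ are at most $C\jb v^{\gamma+2s+1}r^{-d-2s}$. By \eqref{e:rep1} and \eqref{e:rep2}, both have integral in $v'$ at least $c\jb v^{\gamma+2s}r^{-2s}$, provided $r\le c_0'\jb v/2$. Removing $Z$ costs at most $C\eps_0\jb v^{\gamma+2s}r^{-2s}$.
\end{proof}

\subsection{Error due to the velocity dependence of the barrier}

The following estimate is essentially contained in \cite{IMS,IL}.

\begin{lemma}[Error term]\label{l:error}
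If $A=N\jb v^{-q}$ with $q\in[0,d+1]$, then $L_fA\le C\jb v^\gamma A$.
\end{lemma}

\begin{proof}
We use \eqref{e:rep2}. If $|z|\le\jb v/2$, we apply Taylor's formula. If $|z|>\jb v/2$ and $\jb{v+z}\ge\jb v/2$, we use $A(v+z)\le CA(v)$. These two regions contribute at most $C\jb v^{-2s}A(v)$ to the inner integral, hence $C\jb v^\gamma A(v)$ to $L_fA$.

If $\jb{v+z}<\jb v/2$, then $|z|\ge\jb v/2$, and $|w|\ge\jb v/2$ by \eqref{e:geom}. Moreover $A(v+z)\le A(v)\jb v^{d+1}\jb{v+z}^{-d-1}$, and the integrals of $\jb\cdot^{-d-1}$ over hyperplanes are bounded. This region thus contributes at most
\[
CA(v)\jb v^{2-2s}\int_{|w|\ge\jb v/2}f(w)|v-w|^{\gamma+2s}\dd w\le C\jb v^\gamma A(v).\qedhere
\]
\end{proof}

\subsection{Monotonicity}

\begin{proposition}[Monotonicity of the mass of the excess]\label{p:monotone}
There are universal $N_0,c_*>0$ such that the following holds. Let $A=N(t)\jb v^{-q}$ with $q\in[0,d+1]$, $N\ge N_0$ and $f_b\le A$. Assume either that $N$ is constant, or that $q\le q_*$ and $-\dot N\le c_*N^{1+\frac{2s}d}$. Then $\iint(f-A)_+\dd v\dd x$ is non-increasing on the set of regular times.
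\end{proposition}

\begin{proof}
Set
\[
\Theta(v)=N^{\frac{2s}d}\jb v^{\gamma+2s-\frac{2s}d(q-1)_+}.
\]
The exponent of $\jb v$ lies in $[\gamma,2]$, and it is non-negative if $q\le q_*$.

\textsc{Step 1. The two dissipation terms.}
Define $r=r(v)$ by $r^d=C_1\jb v^{(q-1)_+}/N$, with a large universal $C_1$. Then $\jb v^{\gamma+2s}r^{-2s}$ is a constant multiple of $\Theta$, and $r\le CN^{-1/d}\jb v\le\eps_0\jb v$ if $N_0$ is large. Let $Z=B_r(v)\cap\{f>A/2\}$. The energy bound gives $|Z|\le C\jb v^{q-2}/N\le\eps_0r^d/\jb v$. By Lemma~\ref{l:coercivity},
\begin{equation}\label{e:two}
\int(A'-f')_+K_f(v,v')\dd v'\ge c\,\Theta A,\qquad\int_{\{f'\le A'\}}K_f(v',v)\dd v'\ge c\,\Theta .
\end{equation}

\textsc{Step 2. The convolution for $\gamma<0$.}
We claim that, given $\eta>0$, we have $S_h\le\eta\Theta$ if $N_0$ is large. Let $\eps\in(0,1)$, and take $N_0$ so large that $r/\eps\le\jb v/2$. Split $S_h(v)$ at the distances $\eps r$ and $r/\eps$ from $v$. Since $A(v)r^d\le C$,
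\[
S_h(v)\le r^\gamma\bigg(C\eps^{d+\gamma}+\eps^\gamma\int_{B_{r/\eps}(v)}f\dd w+M_0\eps^{-\gamma}\bigg).
\]
For fixed $\eps$, the integral tends to $0$ as $N\to\infty$, uniformly in $v$. For large $v$ this follows from the energy bound, and for bounded $v$ from uniform integrability. Finally $r^\gamma\le\jb v^{\gamma+2s}r^{-2s}\le C\Theta$. Choosing first $\eps$ and then $N_0$ proves the claim.

\textsc{Step 3. Conclusion.}
Apply \eqref{e:suitable} to $A+a$ with $a>0$, and denote by $g_a,\chi_a$ the associated functions. By \eqref{e:two} and Lemma~\ref{l:error},
\[
\frac{\dd}{\dd t}\iint g_a+c\iint\Theta g_a\le\iint\chi_aA\Big(-c\,\Theta+C\jb v^\gamma+c_bS_f-\frac{\dot N}N\Big)+c_b\iint a\chi_aS_f .
\]
We have $\jb v^\gamma\le N_0^{-2s/d}\Theta$ and $-\dot N/N\le c_*\Theta$. If $\gamma\ge0$, then $S_f\le C\jb v^\gamma$, so the bracket is negative for $N_0$ large and $c_*$ small.

If $\gamma<0$, write $S_f=S_h+S_g$. The term $S_h$ is absorbed in the bracket by Step~2. For the other one, $\chi_aA\le h$ gives
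\[
\int\chi_aAS_g\dd v\le\int hS_g\dd v=\int gS_h\dd v\le\eta\int\Theta g\dd v<\infty .
\]
We take $c_b\eta\le c$, integrate in time, and let $a\to0$, using \eqref{e:small-a} and $g_a\uparrow g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:poly}]
Let $N(t)=N_1(1+t^{-d/2s})$ with $N_1\ge\max(N_0,C_b)$ and $c_*N_1^{2s/d}\ge\frac d{2s}$. Proposition~\ref{p:monotone} applies. Since $N(t)\to\infty$ as $t\to0$, the energy bound and uniform integrability give $\iint(f-A)_+\to0$ as $t\to0$. Hence $f\le A$.
\end{proof}

\section{A weighted inequality}

For a barrier $A$, we set
\[
I(v)=\pv\int\big(h(v')-A(v)\big)K_f(v,v')\dd v'=L_fA(v)-\int(A'-f')_+K_f(v,v')\dd v'\in[-\infty,\infty).
\]
There is no weight in \eqref{e:suitable}, but one can be produced by integrating over a family of barriers.

\begin{lemma}[Superposition of barriers]\label{l:weighted}
Let $t_1<t_2$ be regular times, with $f$ bounded on $(t_1,t_2)$. Let $A$ be a barrier on $[t_1,t_2]$ with $f_b\le A$. Let $F\ge0$ be such that
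\[
I+c_bAS_f-\partial_tA\le F\qquad\text{a.e. in }\{f>A\}.
\]
Then, for every $L\ge1$,
\[
\bigg[\iint W_Lg\dd v\dd x\bigg]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int_\Omega\bigg\{\int W_LF\dd v+\iint g(w)f(u)T_L(w,u)\dd u\dd w\bigg\}\dd x\dd t .
\]
\end{lemma}

\begin{proof}
Write $W=W_L$ and $K^\delta=K_f\un_{\{|v-v'|>\delta\}}$.

\textsc{Step 1. Truncation of the kernel.}
For any barrier,
\[
-(1-\chi)g'-\chi(A'-f')_++\chi(A'-A)=\chi(f'-f)+g-g' .
\]
Suppose that $\inf A>0$ and $f_b\le A$. In \eqref{e:suitable}, we discard the dissipation coming from $|v-v'|\le\delta$, and we estimate the corresponding part of $L_fA$ by Taylor's formula. This gives
\begin{equation}\label{e:truncated}
\bigg[\iint g\bigg]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int_\Omega\bigg\{\iint\big(\chi(f'-f)+g-g'\big)K^\delta+\int\chi(c_bAS_f-\partial_tA)\bigg\}+O(\delta^{2-2s}).
\end{equation}
The error depends on $A$ only through $\|D^2A\|_\infty$ and $\inf A$. All integrals converge absolutely, because $\int\chi\jb v^2\dd v\le C/\inf A$ and $f$ is bounded.

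\textsc{Step 2. Superposition.}
Let now $A$ be as in the statement, and fix $a,\eps>0$. Let $g_a,h_a,\chi_a$ be associated with $A+a$, and set $\omega=\eps g_a^{1/3}$. We apply \eqref{e:truncated} to the barriers
\[
A^\tau=A+a+\eps^{-3}(\tau-W)_+^3,\qquad0<\tau<\sup W+\eps\|f\|_\infty^{1/3},
\]
and we integrate in $\tau$. We have $f>A^\tau$ exactly when $\chi_a=1$ and $\tau<W+\omega$. Hence
\[
\int\chi^\tau\dd\tau=\chi_aW+\omega,\qquad\int g^\tau\dd\tau=\big(W+\tfrac34\omega\big)g_a,\qquad\int\chi^\tau A^\tau\dd\tau=(\chi_aW+\omega)(A+a)+\tfrac14\omega g_a .
\]
After this integration, the factor in front of $K^\delta$ is
\[
\big[\chi_aW(f'-f)+Wg_a-W'g_a'\big]+\big[\omega(f'-f)+\tfrac34\omega g_a-\tfrac34\omega'g_a'\big].
\]
Write $f'-f=(g_a'-g_a)+(h_a'-h_a)$. Where $\chi_a=1$, we have $h_a'-h_a\le h'-A\le A'-A$. The first bracket is therefore at most
\[
\chi_aW(h'-A)+g_a'(W-W').
\]
The function $y\mapsto\frac34\eps y^{4/3}$ is convex, with derivative $\omega$ at $y=g_a$. So the second bracket is at most $\omega(A'-A)$.

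\textsc{Step 3. Passing to the limit.}
Let $\delta\to0$. The term $\chi_aW(h'-A)$ gives $\int\chi_aWI$, by monotone convergence for the part involving $(A'-f')_+$. By \eqref{e:rep1} and \eqref{e:T}, the term $g_a'(W-W')$ gives $\iint g_a(w)f(u)T_L(w,u)$. The term $\omega(A'-A)$ gives $\int\omega L_fA$.

Next let $\eps\to0$. Since $\omega\le\eps\|f\|_\infty^{1/3}\chi_a$, all terms containing $\omega$ disappear. By the assumption on $F$, we are left with
\[
\bigg[\iint Wg_a\bigg]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int_\Omega\bigg\{\int W\big(F+c_ba\chi_aS_f\big)+\iint g_a(w)f(u)T_L(w,u)\bigg\}.
\]
Finally let $a\to0$, using \eqref{e:small-a} and dominated convergence.
\end{proof}

\section{The collision operator at large velocities}

We say that $\varphi:[0,\infty)\to[0,\infty)$ is \emph{admissible of size $\alpha\ge0$} if it is continuous, concave and non-decreasing, vanishes at $0$, is $C^2$ on $[1,\infty)$, and satisfies
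\[
\varphi(\xi)\le\alpha\xi,\qquad-\xi\varphi''(\xi)\le2\varphi'(\xi)\qquad\text{for }\xi\ge1 .
\]
Such a function is subadditive, and $\varphi'\le\alpha$ on $[1,\infty)$. In this section $(t,x)$ is fixed and
\begin{equation}\label{e:barrier}
A(v)=N\jb v^{-q}e^{-\varphi(\jb v^2)},\qquad\Lambda(v)=\jb v^\gamma\Big(\frac q2+\jb v^2\varphi'(\jb v^2)\Big)^s .
\end{equation}
One term cannot be controlled pointwise. It describes slow particles that are hit by the excess:
\[
\mathcal G(v)=\int_{\jb{v'}\le\jb v/2}h(v')K_g(v,v')\dd v' .
\]

\begin{proposition}[Barrier estimate]\label{p:barrier}
There are universal constants $c_1>0$ and $q_1\ge\max(d+7,\frac{d+2}s)$, and for each $q\ge q_1$ constants $R_q,C_q\ge1$, with the following property. Let $\varphi$ be admissible of size $\alpha\le\min(N^{-1},R_q^{-2})$ and let $\jb v\ge R_q$. If $\gamma<0$, assume also that $f(w)\le\jb v\jb w^{-d-1}$ for a.e. $w$. Then, at the point $v$,
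\[
I+c_bAS_f\le-c_1\Lambda A+\mathcal G+C_qN\jb v^{2-q}\int g(w)\jb w^2\dd w .
\]
If $\varphi=0$, the last term can be omitted.
\end{proposition}

\begin{proof}
Write $\xi=\jb v^2$ and $A=Ne^{-\psi(\xi)}$, where $\psi=\frac q2\ln+\varphi$. Set $\ell=\psi'(\xi)^{-1/2}$. Then
\[
\Lambda=\jb v^{\gamma+2s}\ell^{-2s},\qquad\ell^2\le\xi/2,\qquad\ell^{-2}\le\big(\tfrac q2+1\big)R_q^{-2}.
\]
In particular $\ell$ is as large as we wish once $R_q$ is large. The function $y\mapsto y^2\psi'(y)$ is non-decreasing on $[1,\infty)$, so on $[\xi/2,2\xi]$ we have
\begin{equation}\label{e:psi}
\tfrac14\ell^{-2}\le\psi'\le4\ell^{-2},\qquad0\le-\psi''\le C\ell^{-4}.
\end{equation}
By \eqref{e:rep2},
\[
I=\int f(w)|v-w|^{\gamma+2s}J(w)\dd w,\qquad J(w)=\pv\int_{z\perp v-w}\big(h(v+z)-A(v)\big)\dd\nu(z).
\]

\textsc{Step 1. An exponential moment of $h$.}
We use $h\le f$ where $\alpha\jb w^2\le1$, and $h\le A$ elsewhere. This gives
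\begin{equation}\label{e:exp-moment}
\int h(w)e^{\varphi(|w|^2)}\jb w^2\dd w\le3(M_0+E_0)+N\alpha\int\jb w^{4-q}\dd w\le C .
\end{equation}
The constant depends neither on $N$ nor on $q$.

\textsc{Step 2. Small jumps.}
Let $r_w=\ell^2/(4(\ell+|p|))$. For $|z|\le r_w$, the increment $|z|^2+2p\cdot z$ in \eqref{e:geom} has absolute value at most $\ell^2$. We expand $y\mapsto e^{-\psi(y)}$ around $\xi$, using \eqref{e:psi} and $\psi'\ge0$:
\[
A(v+z)-A(v)\le A(v)\Big(-2\psi'(\xi)\,p\cdot z+C\ell^{-4}\big(|z|^2+2p\cdot z\big)^2\Big).
\]
The first term is odd in $z$, and the second is at most $C|z|^2/r_w^2$. Since $h\le A$,
\begin{equation}\label{e:small-jumps}
\pv\int_{|z|<r}\big(h(v+z)-A(v)\big)\dd\nu\le CA(v)\,r^{2-2s}r_w^{-2}\qquad\text{for }r\le r_w .
\end{equation}

\textsc{Step 3. Slow partners.}
Let $|w|\le\delta_0\ell$ with $\delta_0\le\frac1{32}$, so that $r_w\ge\ell/8\ge4\delta_0\ell$. If $|z|\ge4\delta_0\ell$, then $\jb{v+z}^2\ge\xi+|z|^2/2$, and the integrand of $J$ is non-positive. If $|z|\ge\ell$, then \eqref{e:psi} gives $A(v+z)\le e^{-1/8}A(v)$. Together with \eqref{e:small-jumps} for $r=4\delta_0\ell$, this yields
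\[
J(w)\le\big(-c+C\delta_0^{2-2s}\big)\ell^{-2s}A(v).
\]
We fix a universal $\delta_0$ for which the bracket is at most $-c/2$. For $R_q$ large, half of the mass of $f$ lies in $\{|w|\le\min(\delta_0\ell,|v|/2)\}$. So the region $|w|\le\delta_0\ell$ contributes at most $-c\Lambda A$ to $I$, with $c$ universal.

\textsc{Step 4. Fast partners.}
Let $|w|>\delta_0\ell$. We postpone to Step~5 the jumps with $\jb{v+z}\le\jb v/2$. For the others, \eqref{e:geom} and subadditivity give
\[
A(v+z)\le\mu(w):=2^q\min\big(A(v)e^{\varphi(|w|^2)},\,N\jb v^{-q}\big).
\]
Note that $\mu(w)\ge A(v)$. By \eqref{e:small-jumps} with $r=r_w$, these jumps contribute at most $Cr_w^{-2s}\mu(w)$ to $J(w)$. By \eqref{e:elem},
\[
|v-w|^{\gamma+2s}r_w^{-2s}\le C\Lambda\ell^{-2}|w|^2 .
\]
If $\varphi=0$, the energy bound shows that the contribution to $I$ is at most $C_q\ell^{-2}\Lambda A$. In general we write $f(w)=h(w)+g(w)$. For $h$ we use the first bound in $\mu$ and \eqref{e:exp-moment}. For $g$ we use the second bound and $\Lambda\ell^{-2}\le\jb v^2$. The contribution is then at most
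\[
C_q\ell^{-2}\Lambda A+C_qN\jb v^{2-q}\int g\jb w^2\dd w .
\]

\textsc{Step 5. Jumps to small velocities.}
Since $f\le A+g$, the postponed jumps contribute at most
\[
\mathcal G(v)+\int_{\jb{v'}\le\jb v/2}h(v')K_A(v,v')\dd v' .
\]
Here $|v-v'|\ge\jb v/2$. For $y\perp v-v'$ we have $\jb{v+y}^2=\xi+|y|^2+2v'\cdot y$, and therefore
\[
\jb{v+y}^2\ge\xi-|v'|^2,\qquad\jb{v+y}^2\ge\tfrac14\big(\xi+\tfrac12|y|^2\big).
\]
If $|v'|^2\le\xi/q$, the factor $\frac14$ can be replaced with $1-\frac2q$, and $(1-\frac2q)^{-q/2}\le4$. In both cases,
\[
A(v+y)\le4A(v)e^{\varphi(|v'|^2)}\Big(1+q2^q\frac{|v'|^2}\xi\Big)\Big(1+\frac{|y|^2}{2\xi}\Big)^{-\frac{d+4}2}.
\]
We insert this in \eqref{e:K}. The integral in $y$ converges because $\gamma+2s\le2$, and we get
\[
K_A(v,v')\le C\jb v^\gamma A(v)e^{\varphi(|v'|^2)}\big(1+C_q|v'|^2/\xi\big).
\]
By \eqref{e:exp-moment}, the integral of $h'K_A$ above is at most $(C+C_q\xi^{-1})\jb v^\gamma A$.

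\textsc{Step 6. Conclusion.}
We have $S_f(v)\le C\jb v^\gamma$. For $\gamma<0$, this follows from the mass bound in $|v-w|\ge\jb v/2$, and from the additional assumption in $|v-w|<\jb v/2$. Apart from the two terms involving $g$, we have thus bounded $I+c_bAS_f$ by
\[
\big(-c+C_q\ell^{-2}\big)\Lambda A+\big(C+C_q\xi^{-1}\big)\jb v^\gamma A .
\]
Recall that $\Lambda\ge(q/2)^s\jb v^\gamma$. We choose $q_1$ so that $C\le\frac c4(q_1/2)^s$. Then we choose $R_q$ so that the terms with $C_q$ add up to at most $\frac c4\Lambda A$.
\end{proof}

\section{Proof of the exponential estimates}

\subsection{A comparison principle}

\begin{proposition}[Energy of the excess]\label{p:comparison}
Let $t_1<t_2$ be regular times. Assume that $f\le C_0$ in $(t_1,t_2)$ and that $f$ creates no energy there. Let $q\ge q_1$, and let $A$ be a barrier on $[t_1,t_2]$ of the form \eqref{e:barrier}, where $N=N(t)$ and $\varphi=\varphi(t,\cdot)$ is admissible of size at most $\min(N^{-1},R_q^{-2})$. Assume that $f_b\le A$ and that, for some $R(t)\ge R_q$,
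\[
A\ge C_0\quad\text{for }\jb v\le R(t),\qquad-\partial_tA\le c_1\Lambda A\quad\text{for }\jb v>R(t).
\]
If $\gamma<0$, assume also that $f\le R(t)\jb v^{-d-1}$. Then $U(t)=\iint\jb v^2g\dd v\dd x$ satisfies
\[
U(t_2)\le e^{\mathcal K(t_2-t_1)}U(t_1),\qquad\mathcal K=C_q\operatorname*{ess\,sup}_{t,x}\bigg(1+C_0+R^{-2}\int h\jb u^{2+\gamma}\dd u+N\un_{\{\varphi\not\equiv0\}}\bigg).
\]
\end{proposition}

\begin{proof}
The excess is supported in $\jb v>R(t)$. By Proposition~\ref{p:barrier}, Lemma~\ref{l:weighted} applies with
\[
F=\mathcal G+C_qN\un_{\{\varphi\not\equiv0\}}\jb v^{2-q}\int g\jb w^2\dd w .
\]
Since $q>d+4$, the second term contributes at most $\mathcal K\int g\jb w^2$ to $\int W_LF$. It remains to estimate, for fixed $(t,x)$,
\[
X_L=\int W_L\mathcal G\dd v+\iint g(w)f(u)T_L(w,u)\dd u\dd w .
\]
The inequality $\jb u\le\jb{u'}/2$ implies $|u'-u|\ge\jb u$. So \eqref{e:rep1} gives
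\[
\int W_L\mathcal G\dd v\le\iint g(w)h(u)\,r^\gamma\int_{|z|\ge\jb u}b\,W_L(u')\dd\sigma\dd u\dd w .
\]
In the second term of $X_L$ we write $f(u)=g(u)+h(u)$. We symmetrise the part with $g(u)$. In the part with $h(u)$ we use $T_L(w,u)=\Delta_L-T_L(u,w)$. The terms $W_L(u')$ with $|z|\ge\jb u$ cancel, and we obtain
\[
X_L\le\iint g(w)\big(\tfrac12g(u)+h(u)\big)\Delta_L\dd u\dd w+\iint g(w)h(u)Y_L(u,w)\dd u\dd w,
\]
where
\[
Y_L=r^\gamma\int_{|z|\ge\jb u}b\,W_L(u)\dd\sigma-r^\gamma\,\pv\int_{|z|<\jb u}b\,\big(W_L(u')-W_L(u)\big)\dd\sigma .
\]
The first integral is at most $\iint f(u)f(w)(\Delta_L)_+$. By \eqref{e:angular} and \eqref{e:means}, uniformly in $L$,
\[
Y_L\le C\big(r^{\gamma+2s}\jb u^{2-2s}+\jb ur^{\gamma+1}\un_{r<\jb u}\big)\le C\big(\jb w^2\jb u^2+\jb u^{2+\gamma}+\jb wr^{\gamma+1}\un_{r<1}\big).
\]
We have $h\le C_0$, $\gamma+1>-d$ and $\int g\le R^{-2}\int g\jb w^2$. Hence the second integral is at most $\mathcal K\int g\jb w^2$.

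We now let $L\to\infty$ along a sequence given by \eqref{e:delta-plus}. This yields $U(t)\le U(t_1)+2\mathcal K\int_{t_1}^tU$ for every regular $t\in(t_1,t_2]$. Since $U$ is bounded, Gronwall's lemma concludes the proof, after doubling $C_q$.
\end{proof}

\subsection{Propagation}

\begin{proof}[Proof of Theorem~\ref{t:gauss}]
Here constants may depend on $C_b,\beta,\varrho$. Proposition~\ref{p:monotone}, with $q=d+1$ and a large constant $N$, gives $f\le C_0\jb v^{-d-1}$ for all times.

Let $q=q_1$ and $R=\max(R_q,C_0)$. Choose $N\ge3C_0R^q$ so large that
\[
C_be^{-\beta|v|^\varrho}\le N\jb v^{-q}e^{-\frac\beta2\jb v^\varrho}.
\]
Let $\alpha=\min(\beta/2,N^{-1},R^{-2})$. The function $\varphi(\xi)=\alpha\xi^{\varrho/2}$ is admissible of size $\alpha$. The corresponding barrier $A$ does not depend on time and lies above $\fin$ and $f_b$. For $\jb v\le R$ we have $\varphi\le1$, hence $A\ge C_0$. Proposition~\ref{p:comparison} applies with $t_1=0$, $U(0)=0$ and $\mathcal K<\infty$. Thus $f\le A$.
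\end{proof}

\subsection{Appearance}

We first generate polynomial decay. This step also covers in-flow data that only decay polynomially.

\begin{proposition}[Arbitrary polynomial decay]\label{p:arbitrary}
Let $\gamma>0$ and $q\ge q_1$. Assume (i) of Theorem~\ref{t:hard} and $f_b\le C_b(1+t^{-\frac d{2s}})\jb v^{-q}$. Then
\[
f\le C\big(1+t^{-\frac d{2s}-\frac q\gamma}\big)\jb v^{-q},
\]
where $C$ only depends on $q$, $C_b$ and universal constants.
\end{proposition}

\begin{proof}
Let $0<t_1<t_2$ be regular times. By Theorem~\ref{t:poly}, $f\le C_0:=C(1+t_1^{-d/2s})$ after time $t_1$, and we may assume $C\ge C_b$. For $\delta>0$, take $\varphi=0$ and
\[
A=C_0R(t)^q\jb v^{-q},\qquad R(t)=R_q+\Big(\frac{c_1\gamma}q(t-t_1+\delta)\Big)^{-1/\gamma}.
\]
Then $-q\dot R/R\le c_1R^\gamma\le c_1\Lambda$ for $\jb v>R$, so Proposition~\ref{p:comparison} applies.

We claim that $\mathcal K$ is bounded independently of $\delta$. We use $h\le f$ for $\jb u\le R^{2/\gamma}$ and $h\le A$ elsewhere:
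\[
\int h\jb u^{2+\gamma}\dd u\le CR^2+C_qC_0R^{q+\frac2\gamma(d+2+\gamma-q)}\le C_q(1+C_0)R^2 .
\]
The last inequality holds because $q(2-\gamma)\ge2sq\ge2(d+2)$.

As $\delta\to0$ we have $R(t_1)\to\infty$, so $U(t_1)\to0$ by dominated convergence. Hence $f(t_2)$ lies below the barrier with $\delta=0$. It remains to choose $t_1\in(t_2/4,t_2/2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hard}]
Clearly (iii) implies (ii), and (ii) implies (i) by Lemma~\ref{l:delta}. Assume (i). Constants may now depend on $C_b$ and $\beta$.

Let $q=q_1$ and $\kappa=\frac d{2s}+\frac q\gamma$. Fix a regular time $t_2>0$, let $\bar t=\min(t_2,1)$, and pick a regular $t_1\in(\bar t/4,\bar t/2)$. By Proposition~\ref{p:arbitrary}, $f\le C_0\jb v^{-q}$ from time $t_1$ on, with $C_0=C\bar t^{\,-\kappa}$. Enlarging $C$, we also have $f_b\le C_0\jb v^{-q}e^{-\beta\jb v^2/2}$. Set $R=R_q$, $N=3C_0R^q$ and $\alpha=\min(\beta/2,N^{-1})\ge c\bar t^{\,\kappa}$. Note that $\alpha\le R^{-2}$ if $C_0\ge1$. Define
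\[
\varphi(t,\xi)=\Big(\frac1{\alpha\xi}+\frac1{\tau\xi^{\rho/2}}\Big)^{-1},\qquad\tau=\big(c_2(t-t_1)\big)^{\frac1{1-s}},
\]
with $\varphi=0$ if $\tau=0$ or $\xi=0$.

Let $m=1-\rho/2\in[0,1)$ and $y=\alpha\xi^m/\tau$. Denoting $\partial_\xi$ by a prime,
\[
\varphi=\frac{\alpha\xi}{1+y},\qquad\varphi'=\alpha\frac{1+(1-m)y}{(1+y)^2},\qquad-\xi\varphi''=\alpha my\frac{1+m+(1-m)y}{(1+y)^3}.
\]
So $\varphi$ is admissible of size $\alpha$, and $\xi\varphi'\ge\frac\rho2\varphi$. Since $\varphi\le\tau\xi^{\rho/2}$ and $\rho(1-s)=\gamma$, at $\xi=\jb v^2$ we get
\[
\partial_t\varphi=\frac{\dot\tau\varphi^2}{\tau^2\xi^{\rho/2}}\le\dot\tau\tau^{-s}\varphi^s\jb v^{\gamma}=\frac{c_2}{1-s}\varphi^s\jb v^\gamma\le c_1\Lambda
\]
for a small universal $c_2$.

Proposition~\ref{p:comparison} applies with $U(t_1)=0$ and $\mathcal K<\infty$. Hence $f(t_2)\le N\exp(-\varphi(t_2,\jb v^2))$. This is (iii), because $\varphi\ge\frac12\min(\alpha\xi,\tau\xi^{\rho/2})$ and $t_2-t_1\ge t_2/2$.
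\end{proof}

\section{Counterexamples}

We prove Theorem~\ref{t:sharp}. We first recall Kato's identity. Let $F\ge0$ and $G$ be smooth and bounded with bounded derivatives, $F$ having finite mass and energy. Assume that $G_+$ has compact support, or that $F$ and $G$ are Schwartz functions. With $\chi=\un_{\{G>0\}}$,
\begin{equation}\label{e:kato}
\int\chi\,Q(F,G)\dd v=-\iint\big[(1-\chi)G'_++\chi G'_-\big]K_F(v,v')\dd v'\dd v\le0 .
\end{equation}
Indeed, $Q(F,G)$ is the limit as $\delta\to0$ of $\int_{|v-v'|>\delta}\big(G'K_F(v,v')-GK_F(v',v)\big)\dd v'$. For this operator, \eqref{e:kato} follows by exchanging $v$ and $v'$ in the second term. Taking $G=F-A$, we see that a smooth decaying function $F(t,v)$ with $\partial_tF\le Q(F,F)$ satisfies \eqref{e:suitable}, without the integration in $x$ and without the boundary term.

\subsection{Optimality of the polynomial exponent}

The idea is the following. At a velocity $u$, the collision operator mostly sees a thin slab through $u$, which can be filled at a bounded cost in energy. Moreover, \eqref{e:suitable} does not prevent us from rearranging $f$ in $x$, separately for each $v$, so as to refill such slabs again and again.

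We may assume $q_*<q<q_*+1$. Let $\vartheta=\min(1,1+\frac\gamma{2s})$, so that $q_*=1+d\vartheta$, and let $\eps=\frac{q-q_*}{d+3}\le\frac15$. Set
\[
(k_0,k)=\big(d+2+\tfrac\gamma3,\ d+2+\tfrac{2\gamma}3\big)\ \text{ if }\gamma>0,\qquad(k_0,k)=(d+3,\ d+4)\ \text{ if }\gamma\le0 .
\]
A \emph{profile} is a function $\Psi=\exp(-m(\ln\jb v))$, with $m$ smooth, $m(0)=0$, $0\le m'\le k$ and $|m''|\le1$. Then $\jb v^k\Psi$ is non-decreasing in $|v|$, and $|D^2\Psi|\le C\jb v^{-2}\Psi$. We consider the slabs
\[
\Sigma(u)=\big\{u+z:\ |z|\le\jb u^{\vartheta+\eps},\ |z\cdot u|\le\jb u^{\vartheta+2\eps}\big\}.
\]

\begin{lemma}[Filled slabs are depleted slowly]\label{l:slab}
Given $\mathfrak m,\mathcal E>0$, there is $C_*$ with the following property. Let $u\in\R^d$ and let $\Psi$ be a profile. If $F\ge0$ is smooth and bounded, $\int F\ge\mathfrak m$, $\int F\jb v^2\le\mathcal E$ and $F=\Psi$ on $\Sigma(u)$, then
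\[
Q(F,F)(u)\ge-C_*\Psi(u).
\]
\end{lemma}

\begin{proof}
Use \eqref{e:rep2} at $v=u$. For $z\perp u-w$ we have $|z\cdot u|\le|z||p|$. So $u+z\in\Sigma(u)$ if $|z|\le r_w:=\frac12\jb u^\vartheta(1+|p|\jb u^{-2\eps})^{-1}$. By Taylor's formula,
\[
\pv\int\big(F(u+z)-F(u)\big)\dd\nu\ge-Cr_w^{-2s}\Psi(u)+\int_{|z|>r_w}F(u+z)\dd\nu .
\]
By \eqref{e:elem} with $\ell=\jb u^{2\eps}$,
\[
|u-w|^{\gamma+2s}r_w^{-2s}\le C\jb u^{\gamma_+}\big(1+|w|^2\jb u^{-4\eps}\big).
\]
This proves the lemma if $\gamma\le0$, or if $u$ stays in a bounded set.

Let $\gamma>0$. We show that $Q(F,F)(u)\ge0$ for large $u$. Fix $M\ge1$, and let $\mathfrak m_M=\int_{B_M}F\ge\mathfrak m-\mathcal E/M^2$. Below, $o(1)$ refers to $|u|\to\infty$ and is uniform in $F$ and $\Psi$. We divide all contributions by $|u|^\gamma\Psi(u)$.

\emph{Partners with $|w|\le M$.} In polar coordinates, $|u-w|^{2s}\dd\nu=b\,(\cos\frac\theta2)^{-d-\gamma}\dd\sigma$, with $|z|=|u-w|\tan\frac\theta2$. Let $\theta_0>0$ be small. For $\theta\in[\theta_0,\pi-\theta_0]$ and large $u$, the point $u+z$ lies in $\Sigma(u)$, and $\jb u/\jb{u+z}\to\cos\frac\theta2$ uniformly. Hence $F(u+z)\ge(\cos^k\frac\theta2-o(1))\Psi(u)$. The angles $\theta<\theta_0$ cost $O(\theta_0^{2-2s})$ by Taylor's formula, and the angles $\theta>\pi-\theta_0$ cost $O(\theta_0^{2s})$ since $F\ge0$. As $\theta_0$ is arbitrary, these partners contribute at least
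\[
\mathfrak m_M\int b\,(\cos\tfrac\theta2)^{-d-\gamma}\big(\cos^k\tfrac\theta2-1\big)\dd\sigma-o(1).
\]

\emph{Partners with $|w|>M$.} By the first paragraph, they contribute at least $-C\mathcal E/M^2-o(1)$, plus the gain from $|z|>r_w$. For large $u$, \eqref{e:geom} shows that this gain includes all of $\int_{B_M}F(v')K_F(u,v')\dd v'$. In polar coordinates, \eqref{e:K} reads
\[
K_F(u,v')=|u-v'|^\gamma\int F(u+y)\,b\,(\sin\tfrac\theta2)^{-d-\gamma}\dd\sigma,\qquad y\perp u-v',\quad|y|=|u-v'|\cot\tfrac\theta2 .
\]
As before, $F(u+y)\ge(\sin^k\frac\theta2-o(1))\Psi(u)$ for $\theta\in[\theta_0,\pi-\theta_0]$. So the gain is at least $\mathfrak m_M\int b\,(\sin\frac\theta2)^{k-d-\gamma}\dd\sigma-o(1)$. The integral is finite since $k-d-\gamma=2-\gamma/3>2s$.

Finally, the term $c_bFS_F$ contributes at least $c_b\mathfrak m_M-o(1)$. Recalling the value of $c_b$, the total is at least
\[
\mathfrak m_M\int b\,\Big((\cos\tfrac\theta2)^{2-\gamma/3}+(\sin\tfrac\theta2)^{2-\gamma/3}-1\Big)\dd\sigma-C\mathcal E/M^2-o(1).
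\]
The integral is positive, so the total is positive for $M$ large and then $u$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}(a)]
\textsc{Step 1. Building blocks.}
Let $P=\jb v^{-k_0}$. Since $q<k_0<k$, there are a profile $\Psi$ and a radius $V'$ such that
\[
P\le\Psi\le\jb v^{-q},\qquad\Psi=\jb v^{-q}\ \text{ in }\overline{B_V},\qquad\Psi=P\ \text{ outside }B_{V'}.
\]
It suffices to raise $m'$ above $k_0$ until $m(y)$ catches up with $k_0y$. For $u\in\R^d$, let $\zeta_u$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $\Sigma(u)$ and supported in the slab $u+2(\Sigma(u)-u)$. Set $F_u=P+\zeta_u(\Psi-P)$.

For large $u$, the doubled slab has measure at most $C\jb u^{d\vartheta-1+(d+1)\eps}$, and $c\jb u\le\jb v\le C\jb u^{1+\eps}$ on it. By the choice of $\eps$, we get $\int F_u\jb v^2\le\mathcal E_0$, with $\mathcal E_0$ independent of $u$ and $V$. Let $C_*$ be given by Lemma~\ref{l:slab} for $\mathfrak m=\frac12\int P$ and $\mathcal E=2\mathcal E_0$. Set $\lambda_0=C_*+2$.

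By the lemma, continuity and compactness, there are points $u_1,\dots,u_J$ and balls $D_j$ centred at $u_j$ with the following properties. The balls cover $\overline{B_{V'}}$. With $F_j=F_{u_j}$, we have $F_j=\Psi$ and $Q(F_j,F_j)\ge-(\lambda_0-1)F_j$ on the doubled ball $2D_j$.

For large $v$ we have $F_j=P$ on $\Sigma(v)$. So the lemma, applied to the profile $P$, shows that $Q(F_j,F_j)/F_j$ is bounded below on $\R^d$. We can thus choose a smooth $\lambda_j(v)\ge\lambda_0$, equal to $\lambda_0$ on $D_j$ and constant outside $2D_j$, such that $Q(F_j,F_j)\ge-(\lambda_j-1)F_j$ everywhere.

Let $\tau$ be small, with $1/\tau$ an integer and $\tau\lambda_j\le\frac12$ for all $j$. For $0\le t\le\tau$, set
\[
G_j(t)=(1-t\lambda_j)F_j,\qquad G_0(t)=(1-t\lambda_0)P .
\]
Then $\partial_tG_j\le Q(G_j,G_j)$ for $0\le j\le J$. For $j\ge1$, this holds on any fixed ball by continuity, if $\tau$ is small. Outside a large ball, $G_j$ is a multiple of $P$ on $\Sigma(v)$, and we use the lemma. For $j=0$ the lemma applies everywhere. Since $\partial_tG_j\le0$, the same inequality holds for $\eta G_j$ with $0<\eta\le1$.

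\textsc{Step 2. Rearrangement.}
For $0\le i<1/\tau$, let $t_i=i\tau$ and $\eta_i=(1-\tau\lambda_0)^i\ge e^{-2\lambda_0}$. Choose disjoint sets $\Omega_{i,j}\subset\Omega$, $1\le j\le J$, of measure $\delta J^{-i}$, with $\delta>0$ small. For $t_i\le t<t_{i+1}$, define
\[
f(t,x,\cdot)=\begin{cases}\eta_iG_j(t-t_i)&\text{if }x\in\Omega_{i,j},\\ \frac12\eta_iG_0(t-t_i)&\text{if }x\in\Omega_{i',j}\text{ for some }i'<i\text{ and some }j,\\ \eta_iG_0(t-t_i)&\text{otherwise.}\end{cases}
\]
By \eqref{e:kato}, inequality \eqref{e:suitable} holds with $f_b=0$ in each interval $(t_i,t_{i+1})$. It remains to check that, for each $v$ and each level $a$, the quantity $\int_\Omega(f-a)_+\dd x$ does not jump upwards at $t_{i+1}$.

At that time, $f$ can only increase on $\Omega'=\bigcup_j\Omega_{i+1,j}$, where it passes from $\eta_{i+1}P$ to at most $\eta_{i+1}\Psi$. There is nothing to prove if $|v|>V'$. Otherwise $v\in D_j$ for some $j$. On $\Omega_{i,j}$, which has the same measure as $\Omega'$, the value of $f$ drops from $\eta_{i+1}\Psi$ to $\frac12\eta_{i+1}P$. This compensates the increase, so $f$ is a suitable weak sub-solution.

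\textsc{Step 3. Conclusion.}
We have $\frac12e^{-2\lambda_0}P\le f\le1$ and $\int f\jb v^2\dd v\le\mathcal E_0$. So \eqref{e:hydro} holds with constants independent of $V$. The function $\ln f$ has bounded second derivatives in $v$ and logarithmic growth, and $f$ has a moment of order larger than $2$. By \eqref{e:angular}, the entropy production is therefore bounded. Finally, if $t_i\le t<t_{i+1}$, $|v|\le V$ and $v\in D_j$, then $f\ge e^{-2\lambda_0}\jb v^{-q}$ for $x\in\Omega_{i,j}$.
\end{proof}

\subsection{Homogeneous solutions}

We now work under the assumptions of (b) and (c), and write $H(f)=\int f\ln f$. We use the following known results on the homogeneous equation.
\begin{enumerate}[(i).]
\item A non-zero radial datum with finite entropy and finite moments of all orders gives rise to a global radial weak solution, which conserves mass and energy and satisfies $H(f(t))\le H(\fin)$ \cite{V}. Its moments of all orders are bounded for positive times \cite{W97}.
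\item Such a solution is a Schwartz function of $v$, locally uniformly in $t>0$ \cite[Theorem~1.2]{AMUXY}. By the equation, it is then smooth in $t>0$ as well.
\item For smooth rapidly decaying solutions with $\gamma>0$, all polynomially weighted derivatives are bounded on $t\ge t_0>0$ in terms of $t_0$, the kernel and the constants in \eqref{e:hydro} \cite{IS}.
\end{enumerate}
We also use a standard observation. Suppose that $f(t)\rightharpoonup f_0$ as $t\to0$, with bounded mass and energy and with $H(f(t))\le H(f_0)$. Then $f(t)\to f_0$ in $L^1$. This follows from the weak lower semicontinuity of $H$ and from
\[
c\|f(t)-f_0\|_{L^1}^2\le H(f(t))+H(f_0)-2H\big(\tfrac12(f(t)+f_0)\big).
\]

\begin{proof}[Proof of Theorem~\ref{t:sharp}(b)]
Let $\mathcal M=e^{-|v|^2}$, and let $\phi\ge0$ be a radial test function with $\int\phi|v|^2=1$. Let $f_n$ be a solution as above with datum $\mathcal M+n^{-d-2}\phi(v/n)$. These data converge to $\mathcal M$ in $L^1$, their entropies converge to $H(\mathcal M)$, and their energy exceeds that of $\mathcal M$ by $1$.

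By (iii), a subsequence converges for $t>0$, in the Schwartz class, to a smooth solution $\tilde f$. This solution has the mass of $\mathcal M$, the larger energy, and $H(\tilde f(t))\le H(\mathcal M)$. By \eqref{e:angular} and the weak formulation, the maps $t\mapsto\int f_n\zeta\dd v$ are Lipschitz uniformly in $n$, for each test function $\zeta$. Hence $\tilde f(t)\rightharpoonup\mathcal M$ as $t\to0$, and the convergence is strong in $L^1$.

Set $f(t)=\mathcal M$ for $t\le1$ and $f(t)=\tilde f(t-1)$ for $t>1$. This function is continuous in $L^1$ and is a smooth solution for $t\ne1$. So it is a weak solution, and it satisfies \eqref{e:hydro} and \eqref{e:suitable} with $f_b=0$. Being radial and independent of $x$, it satisfies the specular and bounce-back conditions. Its entropy production is integrable by the $H$-theorem.

The energy of $f$ jumps at $t=1$. A bound $f\le C\jb v^{-q}$ near $t=1$ with $q>d+2$ would make the energy continuous there, by dominated convergence.
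\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}(c)]
Let $f$ be a solution as above with datum $e^{-\jb v^\rho}$. Let $\Psi=\exp(-\tau(t)\jb v^\rho)$ with $\tau(0)=1$. Since $\Psi$ is a convex function of $\jb v^2$, \eqref{e:geom} gives, for $z\perp v-w$,
\[
\Psi(v+z)+\Psi(v-z)-2\Psi(v)\ge-2\Psi(v)\min\big(1,\tau\jb v^{\rho-2}|z|^2\big).
\]
By \eqref{e:rep2} and $\gamma+s\rho=\rho$,
\[
Q(f,\Psi)\ge L_f\Psi\ge-C\tau^s\jb v^\rho\,\Psi .
\]
Thus $\partial_t\Psi\le Q(f,\Psi)$ if $\tau=(1+Ct)^{1/(1-s)}$ with $C$ large. By \eqref{e:kato} with $G=\Psi-f$, the quantity $\int(\Psi-f)_+\dd v$ is non-increasing for $t>0$. It tends to $0$ as $t\to0$, so $f\ge\Psi$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADVW} R.~Alexandre, L.~Desvillettes, C.~Villani, B.~Wennberg, \emph{Entropy dissipation and long-range interactions}, Arch. Ration. Mech. Anal. 152 (2000).

\bibitem{AMUXY} R.~Alexandre, Y.~Morimoto, S.~Ukai, C.-J.~Xu, T.~Yang, \emph{Smoothing effect of weak solutions for the spatially homogeneous Boltzmann equation without angular cutoff}, Kyoto J. Math. 52 (2012); arXiv:1104.5648.

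\bibitem{ACGM} R.~Alonso, J.~A.~Ca\~nizo, I.~M.~Gamba, C.~Mouhot, \emph{A new approach to the creation and propagation of exponential moments in the Boltzmann equation}, Comm. Partial Differential Equations 38 (2013).

\bibitem{B} A.~V.~Bobylev, \emph{Moment inequalities for the Boltzmann equation and applications to spatially homogeneous problems}, J. Stat. Phys. 88 (1997).

\bibitem{CSS} S.~Cameron, L.~Silvestre, S.~Snelson, \emph{Global a priori estimates for the inhomogeneous Landau equation with moderately soft potentials}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).

\bibitem{CS} S.~Cameron, S.~Snelson, \emph{Velocity decay estimates for Boltzmann equation with hard potentials}, Nonlinearity 33 (2020).

\bibitem{F} N.~Fournier, \emph{On exponential moments of the homogeneous Boltzmann equation for hard potentials without cutoff}, Comm. Math. Phys. 387 (2021).

\bibitem{GPV} I.~M.~Gamba, V.~Panferov, C.~Villani, \emph{Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation}, Arch. Ration. Mech. Anal. 194 (2009).

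\bibitem{GPT} I.~M.~Gamba, N.~Pavlovi\'c, M.~Taskovi\'c, \emph{On pointwise exponentially weighted estimates for the Boltzmann equation}, SIAM J. Math. Anal. 51 (2019).

\bibitem{GHS} W.~Golding, C.~Henderson, L.~Silvestre, \emph{Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations}, arXiv:2605.20426.

\bibitem{GIS} F.~Golse, C.~Imbert, L.~Silvestre, \emph{Partial regularity in time for the space-homogeneous Boltzmann equation with very soft potentials}, preprint (2023).

\bibitem{HST} C.~Henderson, S.~Snelson, A.~Tarfulea, \emph{Decay estimates and continuation for the non-cutoff Boltzmann equation}, arXiv:2311.02235.

\bibitem{IL} C.~Imbert, A.~Loher, \emph{Conditional appearance of decay for the non-cutoff Boltzmann equation in a domain}, arXiv:2501.04368.

\bibitem{IMS} C.~Imbert, C.~Mouhot, L.~Silvestre, \emph{Decay estimates for large velocities in the Boltzmann equation without cutoff}, J. \'Ec. polytech. Math. 7 (2020), 143--184.

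\bibitem{IS} C.~Imbert, L.~Silvestre, \emph{Global regularity estimates for the Boltzmann equation without cut-off}, J. Amer. Math. Soc. 35 (2022).

\bibitem{Lu} X.~Lu, \emph{Conservation of energy, entropy identity, and local stability for the spatially homogeneous Boltzmann equation}, J. Stat. Phys. 96 (1999).

\bibitem{LW} X.~Lu, B.~Wennberg, \emph{Solutions with increasing energy for the spatially homogeneous Boltzmann equation}, Nonlinear Anal. Real World Appl. 3 (2002).

\bibitem{MW} S.~Mischler, B.~Wennberg, \emph{On the spatially homogeneous Boltzmann equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 16 (1999).

\bibitem{OS} Z.~Ouyang, L.~Silvestre, \emph{Conditional $L^\infty$ estimates for the non-cutoff Boltzmann equation in a bounded domain}, arXiv:2305.02392.

\bibitem{S} L.~Silvestre, \emph{A new regularization mechanism for the Boltzmann equation without cut-off}, Comm. Math. Phys. 348 (2016).

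\bibitem{TAGP} M.~Taskovi\'c, R.~Alonso, I.~M.~Gamba, N.~Pavlovi\'c, \emph{On Mittag-Leffler moments for the Boltzmann equation for hard potentials without cutoff}, SIAM J. Math. Anal. 50 (2018).

\bibitem{V} C.~Villani, \emph{On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations}, Arch. Ration. Mech. Anal. 143 (1998).

\bibitem{W97} B.~Wennberg, \emph{Entropy dissipation and moment production for the Boltzmann equation}, J. Stat. Phys. 86 (1997).

\bibitem{W99} B.~Wennberg, \emph{An example of nonuniqueness for solutions to the homogeneous Boltzmann equation}, J. Stat. Phys. 95 (1999).

\end{thebibliography}

\end{document}
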